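\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\de{\mathrm d}
\def\e{\varepsilon}
\def\re{\mathbb R}
\def\one{\mathbf 1}
\def\LL{\mathcal L}
\def\div{\mathop{\rm div}\nolimits}

\title[Energy balance and Griffith's criterion for a Lipschitz moving crack]{Energy-dissipation balance and Griffith's criterion for a Lipschitz moving crack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Mode III crack that grows along a given smooth curve. For all data of finite energy, and every Lipschitz motion of the tip up to and including the wave speed, we prove that the displacement is unique and we compute the energy released. We then show that the wave equation coupled with Griffith's criterion has a solution until the crack crosses the body, with no a priori constraint on the motion. This solution need not be unique.
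\end{abstract}

\maketitle

{\small
\noindent\textbf{Keywords:} dynamic fracture, energy release rate, Griffith's criterion, stress intensity factor

\noindent\textbf{MSC 2020:} 35L05, 35Q74, 35R35, 74H35, 74R10}

\section{Introduction}

This paper deals with a crack running through an elastic body under anti-plane shear. We determine the energy released when the tip has only a Lipschitz motion, and we use the result to solve the problem in which that motion is unknown.

The body occupies a bounded Lipschitz domain $\Omega\subset\re^2$. The crack follows a curve $\gamma\colon[0,L]\to\overline\Omega$, parametrized by arc-length, and at time $t$ it is $\Gamma(t)=\gamma([0,s(t)])$. The displacement satisfies
\begin{equation}\label{wave}
\ddot u-\div(A\nabla u)=f\quad\text{in }\Omega\setminus\Gamma(t),
\end{equation}
with traction-free lips and homogeneous Dirichlet--Neumann conditions on $\partial\Omega$. Its energy is
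\[
\mathcal E(t)=\frac12\int_{\Omega\setminus\Gamma(t)}\big(|\dot u|^2+A\nabla u\cdot\nabla u\big)\,\de x.
\]
For a material of toughness $\kappa$, the \emph{energy-dissipation balance} is the identity
\begin{equation}\label{edb}
\mathcal E(t)-\mathcal E(0)+\int_{s(0)}^{s(t)}\kappa(\ell)\,\de\ell=\int_0^t\langle f,\dot u\rangle_{L^2}\,\de\tau.
\end{equation}

Weak solutions of \eqref{wave} exist for any growing crack \cite{DL,DT}. Uniqueness has been obtained by mapping the cracked domain onto a fixed one, which requires a regular and strictly subsonic motion \cite{NS,DLu,DT}. With this method, and extending \cite{NS}, Caponi, Lucardesi, and Tasso \cite{CLT} proved that
\begin{equation}\label{energy}
\mathcal E(t)-\mathcal E(0)+\frac\pi4\int_0^tk^2(\tau)\,a(s(\tau))\,\dot s(\tau)\,\de\tau=\int_0^t\langle f,\dot u\rangle_{L^2}\,\de\tau,
\end{equation}
where $k$ is the stress intensity factor and $a$ depends on $A$ and $\gamma$. They assume that $s\in C^{3,1}$, that $\dot s^2$ stays strictly below the ellipticity constant of $A$, that $f$ is regular, and that the initial data have a singularity compatible with the motion. For a half-line in a homogeneous plane there are explicit formulas, due to Kostrov \cite{K} and Eshelby \cite{E}; see also \cite{F,HOV}.

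When $s$ is unknown, the existence theorems we are aware of \cite{DLT1,DLT2,Ci} confine the motion to a class of piecewise $C^{3,1}$ functions with prescribed bounds. They replace Griffith's criterion by an approximate maximal dissipation condition within that class. The criterion itself has been treated for the one-dimensional peeling test \cite{DLN}.

We prove three results. Let $c(\ell)$ be the wave speed along the path at $\gamma(\ell)$.

\begin{enumerate}
\item For every Lipschitz $s$ with $0\le\dot s\le c(s)$, all initial data in $H^1\times L^2$, and every $f\in L^1(0,T;L^2)$, the weak solution is unique and satisfies \eqref{energy} with $k\in L^2(0,T)$. The function $G=\frac\pi4a(s)k^2$ is the dynamic energy release rate, and it vanishes where the tip moves at the wave speed (Theorem \ref{main}).
\item For the same data and any positive continuous $\kappa$, there is a motion that satisfies \emph{Griffith's criterion}
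\begin{equation}\label{griffith}
0\le\dot s<c(s),\qquad G\le\kappa(s),\qquad(G-\kappa(s))\,\dot s=0\qquad\text{a.e. in time},
\end{equation}
and hence \eqref{edb}. It exists up to time $T$, or until the tip reaches the end of the path (Theorem \ref{coupled}).
\item The same data can produce infinitely many such motions (Proposition \ref{nonunique}).
\end{enumerate}

In one respect we ask more than \cite{CLT}: we take the path, and $A$ near the path, to be $C^\infty$, whereas $C^{3,1}$ and $C^{2,1}$ suffice there. Away from the path, $A$ need only be measurable. Unlike \cite{DLT2}, we treat neither plane elasticity nor a free path.

The proof does not fix the domain. Following Eshelby's picture \cite{E}, we add to a regular function the waves emitted by each elementary advance of the tip, with an amplitude determined by an Abel equation. The energy released is then computed by Irwin's closure integral \cite{I}. A curved path creates two difficulties. First, the emitted waves are reflected by the lips at grazing angles, and we must show that they do not return to the tip. Second, the estimate of the amplitude degenerates as $\dot s$ approaches $c$. We therefore compute the amplitude in a medium that is faster by a factor $1+\delta$. This costs $\delta^{-1/4}$, while the errors of the construction are of order $\delta^{1/3}$.

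Section \ref{sec-prel} contains the definitions and a local model of the problem. In Section \ref{sec-rep} we construct solutions with an explicit behavior at the tip. Section \ref{sec-bal} is devoted to \eqref{energy}, and Section \ref{sec-grif} to the coupled problem.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation and standing assumptions}
We write $L^pX$ for the space of $L^p$ functions of time with values in $X$, and $\|\cdot\|_*$ for the norm of $L^1L^2$. The Dirac mass at $0$ is $\delta_0$.

The curve $\gamma$ is smooth and simple, and it meets $\partial\Omega$ exactly at its endpoints. Its support is $\Gamma$ and its unit normal is $n$. The matrix $A$ is symmetric, bounded, measurable, and uniformly elliptic in $\Omega$. It is smooth in an open set $\mathcal U\subset\Omega$ containing $\gamma((0,L))$. At the point $\gamma(\ell)$ we set
\[
c(\ell)=|A^{-1/2}\gamma'|^{-1},\qquad a(\ell)=|A^{1/2}n|=\sqrt{\det A}\,/\,c(\ell).
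\]
A Lipschitz function $s\colon[0,T]\to(0,L)$ is \emph{admissible} if $0\le\dot s\le c(s)$ a.e. Given a Borel set $\partial_D\Omega\subset\partial\Omega$, we let $\mathcal V_\ell$ be the space of functions in $H^1(\Omega\setminus\gamma([0,\ell]))$ with zero trace on $\partial_D\Omega$. The data are always
\begin{equation}\label{data}
u^0\in\mathcal V_{s(0)},\qquad u^1\in L^2(\Omega),\qquad f\in L^1(0,T;L^2(\Omega)).
\end{equation}

\begin{definition}
A \emph{weak solution} is a function $u\in L^\infty\mathcal V_{s(T)}$ with $\dot u\in L^\infty L^2$, $u(t)\in\mathcal V_{s(t)}$, and $u(0)=u^0$, such that
\[
\iint\big(-\dot u\dot\varphi+A\nabla u\cdot\nabla\varphi\big)=\iint f\varphi+\langle u^1,\varphi(0)\rangle_{L^2}
\]
for every $\varphi\in L^2\mathcal V_{s(T)}$ with $\dot\varphi\in L^2L^2$, $\varphi(t)\in\mathcal V_{s(t)}$ a.e., and $\varphi(T)=0$.
\end{definition}

As usual, $(u,\dot u)$ is weakly continuous in $H^1\times L^2$, and weak solutions can be restricted to subintervals and concatenated. We define the energy release rate through the domain form of the dynamic $J$-integral (see \cite{F}), which makes sense for any solution of finite energy.

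\begin{definition}\label{defG}
A function $G\in L^1(0,T)$ is the \emph{dynamic energy release rate} of $u$ if
\begin{align*}
\int_0^TG\,\Xi(t,\gamma(s))\cdot\gamma'(s)\,\de t=\iint\Big[&A\nabla u\cdot D\Xi^T\nabla u-\tfrac12\big((\Xi\cdot\nabla)A\big)\nabla u\cdot\nabla u\\
&+\tfrac12(\dot u^2-A\nabla u\cdot\nabla u)\div\Xi-(\dot u\,\dot\Xi+f\,\Xi)\cdot\nabla u\Big]
\end{align*}
for every $\Xi\in C_c^\infty((0,T)\times\mathcal U;\re^2)$ that is tangent to $\Gamma$ along $\Gamma$.
\end{definition}

The right-hand side is an inner variation of the action, so it can be computed in any system of spatial coordinates.

The first part of the next lemma is known \cite{DL,DT}. We recall the argument because we need the second part.

\begin{lemma}\label{galerkin}
If $s$ is continuous and nondecreasing, there is a weak solution such that $\mathcal E(t)\le\mathcal E(0)+\int_0^t\langle f,\dot u\rangle$. For zero initial data, a weak solution also exists when the integrand on the left-hand side of the weak formulation is
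\[
-m'\dot u\dot\varphi-B\cdot(\dot u\nabla\varphi+\dot\varphi\nabla u)+A'\nabla u\cdot\nabla\varphi,
\]
with $m'$, $B$, $A'$ bounded and Lipschitz in space and time, and $m'$, $A'=(A')^T$ uniformly positive.
\end{lemma}

\begin{proof}
Choose nodes $t_i$ and finite-dimensional subspaces of $\mathcal V_{s(t_i)}$ that increase with $i$. Solve the Galerkin system in the $i$-th subspace on $[t_i,t_{i+1}]$, keeping $u$ and $\dot u$ continuous at the nodes. When we test with $\dot u$, the two terms $\dot u\,B\cdot\nabla\dot u$ cancel. This gives the energy identity in the first case and, by Gronwall's lemma, an energy bound in the second.

Now refine the nodes and enlarge the subspaces. A weak limit attains the initial data, and it satisfies the equation for test functions that take values in some $\mathcal V_{s(t_0)}$ and vanish before $t_0$. A small delay in time and a partition of unity show that sums of such functions suffice.
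\end{proof}

\subsection{The local model}\label{model}
Near the tip we use Fermi coordinates $(x,y)$ for the metric $A^{-1}$. Thus $x$ is the length along $\Gamma$ and $y$ is the signed distance from $\Gamma$, both in this metric. Equation \eqref{wave} becomes $Pu=f$, where
\[
P=\partial_t^2-\LL,\qquad\LL u=m^{-1}\big(\partial_x(mb\,u_x)+\partial_y(m\,u_y)\big),\qquad b(x,0)=1.
\]
Here $m\,\de x\,\de y$ is the Lebesgue measure, and $m(x,0)=\sqrt{\det A}$. The speed limit along $\{y=0\}$ is now $1$.

We dilate space and time by the same large factor, divide $m$ by a constant, and modify the coefficients outside $B_{10}$. We may then assume that $m-1$ and $b-1$ belong to $C_c^\infty(B_{20})$ and have $C^4$ norm less than a small absolute constant $\e_0$. The dilation can be chosen uniformly when the tip ranges over a compact part of $\gamma((0,L))$.

The model is set in $\Pi=\{y\ne0\}\subset\re^2$, for $t\le T$, where now $T\in[1,2]$. We write $u^\pm$ for the traces on $\{y=0\}$ and $[u]=u^+-u^-$. The set of motions is
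\[
\mathcal S_T=\{s\ :\ s=0\text{ for }t\le0,\ 0\le\dot s\le1\},
\]
with the topology of uniform convergence. For $\delta\in[0,1]$ let
\[
P_\delta=(1+\delta)^{-2}\partial_t^2-\LL,\qquad
\mathcal B_\delta(u,\varphi)=\iint m\big(-(1+\delta)^{-2}\dot u\dot\varphi+b\,u_x\varphi_x+u_y\varphi_y\big).
\]
Let $\mathcal H_s$ be the space of $\varphi\in H^1((0,T)\times\Pi)$ with $[\varphi]=0$ for $x>s(t)$. A weak solution for $P_\delta$ with source $F$ is a function $u\in\mathcal H_s$ with $(u,\dot u)\in L^\infty(H^1\times L^2)$ and $u(0)=0$, such that $\mathcal B_\delta(u,\varphi)=\iint mF\varphi$ for all $\varphi\in\mathcal H_s$ with $\varphi(T)=0$. Solutions and sources are extended by zero for $t<0$. Lemma \ref{galerkin} applies in this setting with the same proof.

\begin{lemma}\label{fast}
Let $\delta>0$ and $s\in\mathcal S_1$.
\begin{itemize}
\item[(a)] For every $\phi\in C_c^\infty((0,1)\times\Pi)$ there is $z\in\mathcal H_s$ with $z(1)=0$ such that $\mathcal B_\delta(z,\varphi)=\iint m\phi\varphi$ for all $\varphi\in\mathcal H_s$ with $\varphi(0)=0$.
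\item[(b)] The weak solution for $P_\delta$ is unique. It satisfies $\|u\|_{L^\infty H^1}+\|\dot u\|_{L^\infty L^2}\le C\|F\|_*$ with an absolute constant $C$, and it depends continuously on $(s,F)$ for the weak topology of $H^1((0,1)\times\Pi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\beta\in C_c^\infty(\re)$ with $\beta(0)=1$ and $\beta(y)^2\le(1+\delta)b(x,y)$. In the variables $(1-t,\,x-\beta(y)t,\,y)$ the form $\mathcal B_\delta$ is of the type considered in Lemma \ref{galerkin}. The tip is at $s(t)-t$, which is nondecreasing in the new time. This proves (a).

Every weak solution satisfies $\iint m\phi u=\mathcal B_\delta(u,z)=\iint mFz$, so it is unique. The bound follows from Lemma \ref{galerkin}. Finally, if $s_j\to s$ and $\varphi\in\mathcal H_s$, then $\varphi(t,x+\e,y)\in\mathcal H_{s_j}$ for large $j$. Hence weak limits of solutions are solutions.
\end{proof}

\section{Proof of the representation result}\label{sec-rep}

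\subsection{The wave emitted by an advance of the tip}
Fix $\ell\in[0,2]$. The constants in this subsection do not depend on $\ell$. Write $x-\ell+iy=re^{i\vartheta}$ with $|\vartheta|\le\pi$. We only need $t<3$ and $r\le14$. Let $\Sigma^j$ be the class of functions $r^j\Phi(r,\vartheta,\ell)$ with $\Phi$ smooth up to $r=0$ and $\vartheta=\pm\pi$. The basic harmonic function is
\[
\alpha^\flat_\ell=\partial_\ell\operatorname{Im}\sqrt{x-\ell+iy}=\tfrac12r^{-1/2}\sin(\vartheta/2).
\]

Let $(d,\theta)$ be geodesic polar coordinates for $b^{-1}\de x^2+\de y^2$ centered at $(\ell,0)$. We write $d=d_\ell$ when the center matters. The angle $\theta$ is measured from the positive $x$-direction and is continuous off the half-line $\{x\le\ell,\,y=0\}$. The metric is Euclidean at the center, so $d/r-1$ and $\theta-\vartheta$ belong to $\Sigma^1$. Moreover, the metric equals $\de d^2+J^2\de\theta^2$ with $J/d-1\in\Sigma^2$. On the axis we have $r/2\le d\le r$ and $\partial_yd=O(r)$. With $\mu=m\sqrt b$, set
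\[
\alpha^0=\tfrac12\mu(\ell,0)^{1/2}(\mu J)^{-1/2}\sin(\theta/2),
\]
so that $\alpha^0-\alpha^\flat_\ell\in\Sigma^{1/2}$.

Since $\LL d=\partial_d\log(\mu J)$, the function $\alpha^0$ solves the transport equation $2\partial_d\alpha^0+(\LL d)\alpha^0=0$. Therefore
\[
P(\alpha^0\one_{t>d})=-(\LL\alpha^0)\one_{t>d}\quad\text{in }\Pi.
\]
The operator $\mu^{1/2}\LL\mu^{-1/2}$ is the Laplace--Beltrami operator plus a smooth potential, and $J/d-1\in\Sigma^2$. Hence $\LL\alpha^0\in\Sigma^{-1/2}$.

On each of the rays $\vartheta=0,\pm\pi$, the derivative $\partial_y(\alpha^\flat_\ell-\alpha^0)$ is $r^{-1/2}$ times a smooth function. It takes opposite values on the two lips. We can therefore choose
\[
\alpha^1=r^{1/2}\big(c_1\sin(\vartheta/2)+c_2\cos(\vartheta/2)\big)+y\,\alpha^2,\qquad\alpha^2\in\Sigma^{1/2},
\]
so that $\partial_y(\alpha^0+\alpha^1)=\partial_y\alpha^\flat_\ell$ on the three rays. The first term of $\alpha^1$ is harmonic and $b-1=O(y)$, so $\LL\alpha^1\in\Sigma^{-1/2}$.

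Fix a smooth function $\chi$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$, and put
\[
Z^0_\ell=\alpha^0\one_{t>d}+\alpha^1\chi(t/r).
\]
On the axis, for $x>\ell$, we have
\begin{equation}\label{ahead}
\partial_y\big(Z^0_\ell-\one_{t>0}\alpha^\flat_\ell\big)=-\tfrac14r^{-3/2}\one_{0<t<d}+\partial_y\alpha^1\big(\chi(t/r)-\one_{t>d}\big)-\alpha^0\,\partial_yd\;\delta_0(t-d).
\end{equation}
On each lip, that is for $x<\ell$, the same derivative equals
\begin{equation}\label{behind}
q=\beta_1\,\delta_0(t-d)+\beta_0\big(\one_{t>d}-\chi(t/r)\big),\qquad\beta_1\in r^{1/2}C^\infty,\quad\beta_0\in r^{-1/2}C^\infty.
\end{equation}
Both expressions are supported in $\{0\le t\le r\}$. No mass appears at $x=\ell$, because the total variation in $t$ of the left-hand side of \eqref{ahead} is $O(r^{-1/2})$ off the axis as well. We cut $\beta_0$ and $\beta_1$ off in $12<r<13$, which does not change $q$ for $t<3$.

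The traction $q$ has to be removed. Let $M=500$, and take $\varrho\in C_c^\infty(0,1)$ with integral $1$ and vanishing moments of orders $1,\dots,M$. Put $\varrho_\nu(t)=\nu\varrho(\nu t)$. For $\nu=1,2,4,\dots$ define
\[
\eta_1=\varrho,\qquad\eta_\nu=\varrho_\nu-\varrho_{\nu/2},\qquad r_\nu=\nu^{-29/30}.
\]
Let $\chi_\nu(x)$ be a cut-off at scale $r_\nu$, equal to $1$ for $|x-\ell|\le r_\nu$ and to $0$ for $|x-\ell|\ge2r_\nu$. With convolutions in time,
\[
q=\sum_\nu(q'_\nu+q''_\nu),\qquad q'_\nu=\eta_\nu*(\chi_\nu q),\qquad q''_\nu=\eta_\nu*((1-\chi_\nu)q).
\]

The next lemma says that the waves generated by $q''_\nu$ stay behind the point of emission. It is an elementary quantitative instance of the propagation of singularities at a boundary \cite{MS}. The proof uses a weight of variable order with a loss in time, in the spirit of \cite{CL}.

\begin{lemma}\label{noreturn}
Let $U_\nu$ solve $PU_\nu=0$ in one of the half-planes, with $\partial_yU_\nu=-q''_\nu$ on the axis and $U_\nu=0$ for $t<0$. If $\e_0$ is small enough, then
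\[
\|U_\nu\|_{H^1(0,3;H^1(\{x>\ell-r_\nu/3\}))}\le C\nu^{-3}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the Laplace transform of $U_\nu$ at a point $p$ with $\operatorname{Re}p\ge1$. Then
\[
\mathsf a(U,\varphi):=\int m\big(p^2U\bar\varphi+b\,U_x\bar\varphi_x+U_y\bar\varphi_y\big)=\int_{y=0}\mathsf q\,\bar\varphi
\]
for all $\varphi\in H^1$, where
\[
\mathsf q=\pm m\,\hat\eta_\nu(p)(1-\chi_\nu)\Big[\Big(\beta_1+\frac{\beta_0}p\Big)e^{-pd}-\frac{\beta_0}p\,\widehat{\chi'}(pr)\Big].
\]
Set $\|U\|_p^2=|p|^2\|U\|_{L^2}^2+\|\nabla U\|_{L^2}^2$. We have
\begin{equation}\label{coercive}
\operatorname{Re}\big(\bar p\,\mathsf a(U,U)\big)\ge\tfrac12\operatorname{Re}p\,\|U\|_p^2,\qquad\|U\|^2_{L^2(y=0)}\le|p|^{-1}\|U\|_p^2.
\end{equation}
Consequently
\begin{equation}\label{crude}
\|U\|_p\le C|p|^{1/2}\|\mathsf q\|_{L^2}\le C|p|^{1/2}|\hat\eta_\nu(p)|.
\end{equation}
This settles the case of bounded $\nu$.

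For large $\nu$ take $p=\log\nu+i\tau$. Returning to $t\in(0,3)$ by Plancherel's theorem then costs a factor $\nu^3$. Since $|\hat\eta_\nu(p)|\le C\min\{|p|/\nu,\nu/|p|\}^M$, estimate \eqref{crude} is enough outside the range $\nu^{59/60}\le|\tau|\le\nu^2$. Within this range it suffices to prove that
\begin{equation}\label{goal}
\|U\|_{H^1(\{x>\ell-r_\nu/3\})}\le C\nu^{-10}.
\end{equation}
By symmetry we assume $\tau>0$. Note that $\tau r_\nu\ge\nu^{1/60}$.

\emph{Step 1: the wave moves to the left.} Let $\xi$ be the Fourier variable of $x$. Let $\Lambda$ be the multiplier $\nu^{30\,\mathsf m(\xi/\tau)}$, where $\mathsf m\colon\re\to[0,1]$ is Lipschitz, equal to $0$ on $[\frac34,\frac54]$, and equal to $1$ outside $[\frac12,2]$.

On the support of $\mathsf q$ we have $0.9\le-\partial_xd\le1$, and each derivative of the amplitude of $e^{-i\tau d}$ costs at most $Cr_\nu^{-1}$. The term $\widehat{\chi'}(pr)$ is smaller than any power of $\tau r_\nu$. Repeated integration by parts therefore gives $\|\Lambda\mathsf q\|_{L^2}\le C$.

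Let $\mathsf c$ be $m$ or $mb$. For fixed $y$, the operator $\Lambda\mathsf c\Lambda^{-1}-\mathsf c$ has, up to a constant, the kernel
\[
\widehat{(\mathsf c-1)}(\xi-\xi',y)\,\big(\Lambda(\xi)/\Lambda(\xi')-1\big).
\]
The last factor is bounded by $C|\xi-\xi'|\log\nu/\tau$ if $|\xi-\xi'|\le\tau/\log\nu$, and by $\nu^{30}$ otherwise. By Young's inequality the operator has norm at most $C_1\e_0\log\nu/\tau+C\nu^{-3}$, with $C_1$ absolute.

Now test with $\varphi=\Lambda^2U$. If $\e_0$ is small and $\nu$ is large, the commutator terms are absorbed by \eqref{coercive}, and $\|\Lambda U\|_p\le C|p|^{1/2}\le C\nu$. Hence the part of $U$ with frequencies outside $[\tau/2,2\tau]$ has norm $\|\cdot\|_p$ at most $C\nu^{-29}$.

\emph{Step 2: the energy flux has a sign.} Choose a real $\psi\in C_c^\infty(\ell-r_\nu,\ell-r_\nu/2)$ with $\int\psi^2=1$ and $|\psi^{(j)}|\le C_jr_\nu^{-j-1/2}$. Put $\phi(x)=\int_{-\infty}^x\psi^2$ and $\Psi=\psi U$. Since $\phi\,\mathsf q=0$, the imaginary part of $\mathsf a(U,\phi U)=0$ reads
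\[
2\tau\log\nu\int m\phi|U|^2=-\int mb\operatorname{Im}(\Psi_x\bar\Psi).
\]
Write $\Psi=\Psi'+\Psi''$, where $\Psi'$ contains the frequencies in $[\tau/4,3\tau]$. Step 1 and the decay of $\hat\psi$ give $\|\Psi''\|_{H^1}\le C\nu^{-55/2}$ and $\|\Psi\|_{H^1}\le C\nu^{5/2}$. Moreover,
\[
\int mb\operatorname{Im}(\Psi'_x\bar\Psi')\ge\Big(\frac\tau4-3\tau\|mb-1\|_\infty\Big)\|\Psi'\|_{L^2}^2\ge0.
\]
It follows that $\|U\|^2_{L^2(\{x>\ell-r_\nu/2\})}\le C\nu^{-25}$. Caccioppoli's inequality, which costs a factor $C(|p|+r_\nu^{-1})$, yields \eqref{goal}.
\end{proof}

\begin{proposition}\label{emission}
There is a distribution $Z_\ell=Z^0_\ell+\sum_\nu(X_{\ell,\nu}+Y_{\ell,\nu})$ on $(-\infty,3)\times\Pi$, all of whose terms vanish for $t<0$, with the following properties.
\begin{itemize}
\item[(i)] $F_\ell:=PZ_\ell$ satisfies $\|F_\ell\|_*\le C$ and $\|F_\ell-F_\ell(\cdot-\e)\|_*\le C\e^{1/3}$ for $0<\e\le1$.
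\item[(ii)] Both traces of $\partial_y(Z_\ell-\one_{t>0}\alpha^\flat_\ell)$ equal the measure \eqref{ahead}, extended by zero to $x\le\ell$.
\item[(iii)] $X_{\ell,\nu}$ has zero traces, and $\sum_\nu\|X_{\ell,\nu}\|_{L^1H^2}\le C$.
\item[(iv)] $Y_{\ell,\nu}\in L^2H^2$ vanishes for $x>\ell-r_\nu/4$. For $\nu\ge2$ it has the form $\nu^{-M}\partial_t^M\tilde Y$ with $\|\tilde Y\|_{L^2H^2}\le C\nu^4$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Y_{\ell,\nu}$ be $U_\nu$ multiplied by a cut-off in $x$ equal to $1$ for $x\le\ell-r_\nu/3$ and to $0$ for $x\ge\ell-r_\nu/4$. Its normal derivative is $-q''_\nu$. By Lemma \ref{noreturn},
\[
\|PY_{\ell,\nu}\|_*+\|\partial_tPY_{\ell,\nu}\|_*\le C\nu^{-1}.
\]
For $\nu\ge2$ we have $\eta_\nu=\nu^{-M}\partial_t^M(\nu\tilde\eta(\nu t))$ with $\tilde\eta\in C_c^\infty(0,2)$. Thus (iv) follows from \eqref{crude}, with $\operatorname{Re}p=1$ and $\tilde\eta$ in place of $\eta$, and from $H^2$ regularity for the Neumann problem in a half-plane.

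For $x<\ell$ write $r'=\ell-x$, and set $X_{\ell,\nu}=-y\,(1-\chi(|y|/r'))\,q'_\nu$. For $x\ge\ell$ set $X_{\ell,\nu}=0$. The normal derivative is $-q'_\nu$. By \eqref{behind}, $q'_\nu$ is supported in $\{r'\le2r_\nu,\ 0\le t\le4r_\nu\}$ and
\[
|\partial_t^i\partial_x^jq'_\nu|\le C\nu^{1+i}(r')^{1/2}(\nu+1/r')^j.
\]
The space-time derivatives of $X_{\ell,\nu}$ up to order two are therefore bounded by $C(\nu^3(r')^{3/2}+\nu(r')^{-1/2})$. Their $\|\cdot\|_*$ norms are at most $C\nu^3r_\nu^{7/2}=C\nu^{-23/60}$, and one more time derivative costs a factor $\nu$. This proves (iii). Since $\sum_\nu\min\{1,\e\nu\}\nu^{-23/60}\le C\e^{1/3}$, the sum $\sum_\nu PX_{\ell,\nu}$ satisfies (i).

Finally,
\[
PZ^0_\ell=-(\LL\alpha^0)\one_{t>d}-(\LL\alpha^1)\chi(t/r)+E,
\]
where $E$ is supported in $\{2t\le r\le4t\}$, $|E|\le Cr^{-3/2}$, and $|\dot E|\le Cr^{-5/2}$. Thus $\|E(t)\|_{L^2}\le Ct^{-1/2}$ and $\|\dot E(t)\|_{L^2}\le Ct^{-3/2}$. As $\LL\alpha^0$ and $\LL\alpha^1$ are $O(r^{-1/2})$, all three terms satisfy (i), even with exponent $1/2$. Property (ii) holds by construction.
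\end{proof}

\subsection{The regular part}
Let $s\in\mathcal S_T$. We denote by $\mathcal R_s$ the space of functions $R$ on $(-\infty,T]\times\Pi$ that vanish for $t\le0$ and satisfy
\begin{gather*}
\dot R\in L^\infty H^1,\qquad\ddot R,\ \LL R\in L^\infty L^2,\qquad[R]=0\ \text{ for }x>s(t),\\
\partial_yR^+=\partial_yR^-=:\sigma_R,\qquad\partial_t\sigma_R=0\ \text{ for }x<s(t).
\end{gather*}
Thus $R$ leaves a static traction on the newly opened lips. By weak continuity, $\LL R(t)\in L^2$ and $\sigma_R(t)\in H^{-1/2}(\re)$ for every $t$, and $\sigma_R(t)$ is supported in $\{x\ge0\}$. We set
\[
\|R\|_t=\operatorname*{ess\,sup}_{\tau<t}\big(\|\dot R(\tau)\|_{H^1}+\|\LL R(\tau)\|_{L^2}\big).
\]

Let $I_\pm$ be the Abel operators $I_\pm\varphi(x)=\pi^{-1/2}\int_0^\infty\varphi(x\mp r)r^{-1/2}\de r$. Their inverses $D_\pm$ have symbols $(\pm i\xi)^{1/2}$. The values of $I_+\varphi$ and $D_+\varphi$ depend only on $\varphi$ to the left, and those of $I_-\varphi$ and $D_-\varphi$ only on $\varphi$ to the right. We have
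\begin{equation}\label{flat}
[\alpha^\flat_\ell]=\sqrt\pi\,I_-\delta_0(\cdot-\ell),\qquad\partial_y(\alpha^\flat_\ell)^\pm=-\tfrac{\sqrt\pi}2D_+\delta_0(\cdot-\ell).
\end{equation}
For $0\le\ell<s(T)$ let $t_\ell=\inf\{t:s(t)>\ell\}$. To $R\in\mathcal R_s$ we associate
\[
g(t,\cdot)=\pi^{-1/2}\big(2I_+\sigma_R(t)+D_-[R](t)\big),\qquad K(t)=g(t,s(t)),\qquad h(\ell)=K(t_\ell).
\]

\begin{lemma}\label{abel}
We have $\|\partial_xg(t)\|_{L^2(\re)}+\|K\|_{C^{1/2}([0,t])}\le C\|R\|_t$. Moreover, the function $Q(t)=R(t)+\int_0^{s(t)}h(\ell)\alpha^\flat_\ell\,\de\ell$ satisfies
\begin{equation}\label{Q}
\partial_yQ^\pm=\tfrac{\sqrt\pi}2D_+\big(g\one_{x>s(t)}\big),\qquad[Q]=\sqrt\pi\,I_-\big(g\one_{x<s(t)}\big).
\end{equation}
\end{lemma}

\begin{proof}
Interior elliptic estimates bound the $L^2$ norm of $\min\{|y|,1\}\nabla^2R$ by $C\|R\|_t$. Since $b(x,0)=1$, we get $\|\Delta R(t)\|_{L^2(\Pi)}\le C\|R\|_t$. The Fourier transform in $x$ gives
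\[
2\hat\sigma_R+|\xi|\widehat{[R]}=-\int_\re\operatorname{sgn}(y)\,e^{-|\xi||y|}\,\widehat{\Delta R}(\xi,y)\,\de y.
\]
The Fourier transform of $\partial_xg$ is $\pi^{-1/2}(i\xi)^{1/2}$ times the left-hand side. The bound on $\partial_xg$ follows from the Cauchy--Schwarz inequality.

Put $\mathfrak h=2\pi^{-1/2}I_+\sigma_R$. If $t<t'$, then $\mathfrak h(t')=\mathfrak h(t)$ on $\{x<s(t)\}$. On this set
\[
g(t')-g(t)=\pi^{-1/2}D_-\big([R](t')-[R](t)\big),
\]
which has $L^2$ norm at most $C(t'-t)\|R\|_{t'}$. Averaging over an interval of length $t'-t$ and using the bound on $\partial_xg$, we obtain
\begin{equation}\label{holder}
|g(t',x)-g(t,x)|\le C(t'-t)^{1/2}\|R\|_{t'}\qquad\text{for }x\le s(t).
\end{equation}
This gives the bound on $K$.

For $x>s(t)$ we have $D_-[R]=0$, so $\mathfrak h=g$. For $x<0$ we have $\mathfrak h=0$. For a.e.\ $x\in(0,s(T))$ and $t>t_x$,
\[
\mathfrak h(t,x)=g(t,x)-\pi^{-1/2}\int_{t_x}^tD_-[\dot R](\tau,x)\,\de\tau,
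\]
and the left-hand side does not depend on $t$. Letting $t\downarrow t_x$ and using \eqref{holder}, we find $\mathfrak h(t,x)=h(x)$. Hence
\[
\mathfrak h=h\one_{0<x<s(t)}+g\one_{x>s(t)},\qquad\pi^{-1/2}D_-[R]=g\one_{x<s(t)}-h\one_{0<x<s(t)}.
\]
Together with \eqref{flat}, these identities prove \eqref{Q}.
\end{proof}

\subsection{Superposition}
For $R\in\mathcal R_s$ we define
\begin{equation}\label{uR}
u_R(t)=R(t)+\int_0^{s(T)}h(\ell)Z_\ell(t-t_\ell)\,\de\ell.
\end{equation}
It depends linearly on $R$, and in $\Pi$ it solves
\[
Pu_R=F_R:=PR+\int_0^{s(T)}h(\ell)F_\ell(\cdot-t_\ell)\,\de\ell\ \in L^1L^2.
\]
At this stage $u_R$ is only a distribution, but its mollifications in time take values in $H^1(\Pi)$. For the terms $X$ and $Y$ this follows from Proposition \ref{emission}. After mollification, $Z^0_\ell$ differs from $\alpha^\flat_\ell$ times a smooth function of $t$ by a term with gradient $O(r^{-1/2})$. Finally, by \eqref{flat}, $\int\varphi(\ell)\alpha^\flat_\ell\,\de\ell$ is locally of class $H^1$ up to the axis whenever $\varphi\in L^2(0,2)$.

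Since $\dot s\le1$, the arrival time $t_\ell+d_\ell(x,0)$ is nondecreasing in $\ell$. We can thus define the \emph{retarded position} of the tip as
\[
\lambda(t,x)=\sup\{\ell<s(t)\ :\ t_\ell+d_\ell(x,0)\le t\},\qquad\sup\emptyset=0.
\]
We have $\lambda\le s(t)$, and $\lambda\ge x$ when $x\le s(t)$. Also, $\lambda(t,x)\ge s(t')$ if $t'+d_{s(t')}(x,0)<t$, and $\lambda(t,x)\le s(t')$ if the opposite strict inequality holds.

Suppose that $v=\dot s(t)$ exists. Since $d/r\to1$ as $r\to0$, the last two inequalities give, as $\e\to0$,
\begin{equation}\label{retarded}
\begin{aligned}
\frac\e{x-\lambda}&\to\frac{1-v}\varsigma&&\text{at the point }(t,\,s(t)+\e\varsigma),\ \varsigma>0,\\
\frac{(\lambda-x)_+}\e&\to\frac{(v\tau-\xi)_+}{1+v}&&\text{at the point }(t+\e\tau,\,s(t)+\e\xi).
\end{aligned}
\end{equation}
Below we write $\rho=|x-s(t)|$, and the constants may depend on $R$.

\begin{proposition}\label{traces}
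The two traces of $\partial_yu_R$ equal the same measure $\sigma$, supported in $\{x\ge s(t)\}$. The jump $w=[u_R]$ is supported in $\{x\le s(t)\}$. For small $\rho$ and $\e$,
\begin{align}
\sigma&=\tfrac12K(t)(x-\lambda)^{-1/2}\one_{x>s(t)}+\sigma',\qquad|\sigma'|(\{\rho\le\e\})\le C\e^{3/4},\label{sigma}\\
w&=2K(t)(\lambda-x)_+^{1/2}+O(\rho)+w'.\label{w}
\end{align}
For every $\mathsf k\in C_c^\infty(\re)$ and $C'>0$, the time convolution $\e^{-2}\mathsf k(\cdot/\e)*w'$ is bounded on $\{\rho\le C'\e\}$, uniformly in $\e$.
\end{proposition}

\begin{proof}
We write $u_R=Q+\int h(\ell)(Z_\ell-\one_{t>0}\alpha^\flat_\ell)(t-t_\ell)\,\de\ell$ and use \eqref{Q} and Proposition \ref{emission}. The measure \eqref{ahead}, shifted by $t_\ell$, is supported where $0\le t-t_\ell\le x-\ell$, hence where $x\ge s(t)$. The jump of the $\ell$-th term is supported where $x\le\ell\le s(t)$. This proves the claims on the supports. We also note that
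\begin{equation}\label{hK}
|h(\ell)-K(t)|\le C|x-\ell|^{1/2}\qquad\text{for }\lambda<\ell<s(t),
\end{equation}
because $0\le t-t_\ell\le|x-\ell|$ for these $\ell$.

\emph{The traction.} For $x>s=s(t)$, formula \eqref{Q} gives
\[
\partial_yQ=\tfrac12K(t)(x-s)^{-1/2}+\tfrac12\int_s^x\partial_xg(t,\ell)(x-\ell)^{-1/2}\de\ell.
\]
The last term has mass $O(\e)$ in $\{\rho\le\e\}$. By \eqref{hK}, the first term of \eqref{ahead} contributes
\[
-\tfrac14\int_\lambda^sh(\ell)(x-\ell)^{-3/2}\de\ell=\tfrac12K(t)\big((x-\lambda)^{-1/2}-(x-s)^{-1/2}\big)+O(|\log\rho|).
\]
The second term of \eqref{ahead} contributes a bounded function.

For the third term, let $e(\ell,x)=x-\ell-d_\ell(x,0)\ge0$. Then $\partial_xe=1-\partial_xd$ and $-\partial_\ell e=1-\cos\theta$, and both quantities are nonnegative and $O(r^2)$. Since $(\partial_yd)^2\le2\partial_xe$ and $2\sin^2(\theta/2)=-\partial_\ell e$, we get
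\[
|\alpha^0\partial_yd|\le Cr^{-1/2}|\nabla e|\le C|\nabla e|^{3/4}.
\]
The third term is concentrated on $t=t_\ell+d$, where $\rho\ge e$. As $e$ is monotone in each variable, $\iint_{\{e\le\e\}}|\nabla e|\,\de\ell\,\de x\le C\e$. By H\"older's inequality, the mass of this term in $\{\rho\le\e\}$ is $O(\e^{3/4})$. This proves \eqref{sigma}.

\emph{The jump.} For $x<s$ we have $[Q]=2K(t)(s-x)^{1/2}+O(\rho)$. For $x<\ell$, the jump of $Z^0_\ell-\one_{t>0}\alpha^\flat_\ell$ is $-r^{-1/2}\one_{0<t<d}+O(r^{1/2})$. Integrating in $\ell$ and using \eqref{hK}, we obtain \eqref{w}, where $w'$ is the contribution of the functions $Y_{\ell,\nu}$.

The $\nu$-th term of $w'$ vanishes for $x>s(t)-r_\nu/4$. Its convolution can therefore be nonzero on $\{\rho\le C'\e\}$ only if $r_\nu\le C\e$, that is, if $\e\nu\ge C^{-1}\nu^{1/30}$. For such $\nu$ we use Proposition \ref{emission}(iv), integrate by parts $M$ times, and apply the embedding $H^2\subset L^\infty$. The convolution is then at most $C\e^{-2}(\e\nu)^{-M}\nu^4\le C\nu^{6-M/30}$, which is summable.
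\end{proof}

\section{The energy-dissipation balance}\label{sec-bal}

We first prove the balance for the functions $u_R$. We then show that their sources are dense, and finally we return to $\Omega$.

Let $\partial=(\partial_t,\partial_x,\partial_y)$ and $\mathsf N=\operatorname{diag}(-m,mb,m)$. Let $\psi(t,x,y)$ be smooth, bounded with its derivatives, and zero near $t=T$. For $j\in\{t,x\}$ we set
\[
\mathcal J_j(\psi)=\iint\Big[(\mathsf N\partial u\cdot\partial\psi)\,\partial_ju-\tfrac12\partial_j(\psi\mathsf N)\partial u\cdot\partial u-m\psi F\partial_ju\Big].
\]
Then $\mathcal J_x(\psi)$ is the right-hand side in Definition \ref{defG} for $\Xi=\psi\partial_x$. The identities to be proved are
\begin{equation}\label{J}
\mathcal J_x(\psi)=\frac\pi4\int_0^T\psi mk^2\,\de t,\qquad\mathcal J_t(\psi)=-\frac\pi4\int_0^T\psi mk^2\dot s\,\de t,
\end{equation}
where $\psi m$ is evaluated at the tip. For $\psi=\psi(t)$, the second identity is the energy balance at a.e.\ time, and it bounds the energy. The first one then bounds $k$. Hence \eqref{J} implies
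\begin{equation}\label{apriori}
\|u\|_{L^\infty H^1}+\|\dot u\|_{L^\infty L^2}+\|k\|_{L^2(0,T)}\le C\|F\|_*,
\end{equation}
with an absolute constant $C$. We shall use the function
\[
\omega(v)=\Big(\frac{1-v}{1+v}\Big)^{1/4}.
\]

\begin{proposition}\label{irwin}
Let $s\in\mathcal S_T$ and $R\in\mathcal R_s$. Then $u=u_R$ is a weak solution for $P$ with source $F=F_R$, and \eqref{J} holds with $k=\omega(\dot s)K$.
\end{proposition}

\begin{proof}
Denote by a subscript $\e$ the time convolution with $\varrho_{1/\e}$. The energy identity in the two half-planes gives
\[
\frac12\int_\Pi m\big(\dot u_\e^2+b(\partial_xu_\e)^2+(\partial_yu_\e)^2\big)(t)=\int_0^t\!\!\int_\Pi mF_\e\dot u_\e-\int_0^t\!\!\int_\re m\sigma_\e\dot w_\e.
\]
The last integrand is supported in $\{s(t)-\e\le x\le s(t)\}$. By Proposition \ref{traces}, on this set $\sigma_\e$ has mass $O(\e^{1/2})$ and $\dot w_\e=O(\e^{-1/2})$. So the energy of $u_\e$ is bounded, and $(u,\dot u)\in L^\infty(H^1\times L^2)$.

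Letting $\e\to0$ in Green's formula, we get
\begin{equation}\label{green}
\mathcal B_0(u,\varphi)=\iint mF\varphi-\iint m\sigma[\varphi]
\end{equation}
for $\varphi\in H^1$ that is smooth in $(t,x)$ and vanishes near $t=T$. By a translation to the left and a mollification, every test function is a limit of such functions with $[\varphi]=0$ near the support of $\sigma$. Hence $u$ is a weak solution.

Now let $\mathsf k\in C_c^\infty(\re^2)$ be odd, with first moments chosen so that
\[
D_\e u(t,x,y)=\e^{-1}\iint\mathsf k(\tau,\xi)\,u(t+\e\tau,x+\e\xi,y)\,\de\tau\,\de\xi
\]
converges to $\partial_ju$. Take $\varphi=\psi D_\e u$ in \eqref{green}. The operator $D_\e$ is skew-adjoint, and the commutator $[D_\e,\psi\mathsf N]$ converges strongly in $L^2$ to $\partial_j(\psi\mathsf N)$. Therefore
\[
\mathcal J_j(\psi)=-\lim_{\e\to0}\iint m\psi\,\sigma\,D_\e w.
\]

The integrand is supported in $\{\rho\le C\e\}$, where $D_\e w=O(\e^{-1/2})$. The terms $\sigma'$, $O(\rho)$, and $w'$ in \eqref{sigma}--\eqref{w} thus contribute $O(\e^{1/4})$. In the remaining integral we put $x=s(t)+\e\varsigma$. The integrand is then dominated by $C\varsigma^{-1/2}\one_{0<\varsigma<C}$, because $\lambda\le s(t)$. By \eqref{retarded}, with $v=\dot s(t)$, the integral converges to
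\[
\int_0^Tm\psi K^2\sqrt{\frac{1-v}{1+v}}\iint\mathsf k(\tau,\xi)\int_0^\infty\frac{(v\tau-\xi-\varsigma)_+^{1/2}}{\varsigma^{1/2}}\,\de\varsigma\,\de\tau\,\de\xi\,\de t.
\]
The innermost integral equals $\frac\pi2(v\tau-\xi)_+$. Since $\mathsf k$ is odd, we may replace it by $\frac\pi4(v\tau-\xi)$. Its integral against $\mathsf k$ is $\frac\pi4v$ for $j=t$ and $-\frac\pi4$ for $j=x$. This proves \eqref{J}.
\end{proof}

\begin{lemma}\label{dense}
There are $\delta_*>0$ and $C$, independent of $s\in\mathcal S_1$, such that the following holds for $0<\delta<\delta_*$ and $F\in C_c^\infty((0,1)\times\re^2)$.
\begin{itemize}
\item[(a)] There is $R\in\mathcal R_s$ with $\|F_R-F\|_*\le C\big(\delta^{1/12}\|F\|_*+\delta\|\dot F\|_*\big)$.
\item[(b)] For fixed $F$ and $\delta$, the associated function $K\in C([0,1])$ depends continuously on $s$.
\item[(c)] Let $V_F$ be the weak solution for $P_\delta$ with source $\dot F$. For every $\phi\in C_c^\infty((0,1)\times\Pi)$ we have $|\iint m\phi V_F|\le C_\phi\,\delta^{-11/12}\|F\|_*$.
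\end{itemize}
\end{lemma}

\begin{proof}
Put $F^\delta_\ell=\varrho_{1/\delta}*F_\ell$. By Proposition \ref{emission}(i), for times less than $1$,
\begin{equation}\label{Fdelta}
\|\partial_tF^\delta_\ell\|_*\le C\delta^{-2/3},\qquad\|F_\ell-F^\delta_\ell\|_*+\|F_\ell((1+\delta)\,\cdot)-F^\delta_\ell\|_*\le C\delta^{1/3}.
\end{equation}

\emph{Step 1: construction of $R$.} For $K\in C([0,1])$ let
\[
\mathcal TK=\int_0^{s(1)}K(t_\ell)F^\delta_\ell(\cdot-t_\ell)\,\de\ell.
\]
Let $V$ be the weak solution for $P_\delta$ with source $\partial_t(F-\mathcal TK)$, and let $R(t)=\int_0^tV$. Then $P_\delta R=F-\mathcal TK$, and the weak formulation for $V$ shows that $R\in\mathcal R_s$. Since $\de\ell=\dot s\,\de t\le\de t$, Lemma \ref{fast}(b) gives
\begin{equation}\label{volterra}
\|R\|_t+\|\ddot R\|_{L^\infty(0,t;L^2)}\le C\Big(\|\dot F\|_*+\delta^{-2/3}\int_0^t|K|\Big).
\end{equation}
By Lemma \ref{abel}, the affine map that sends $K$ to the function associated with $R$ is of Volterra type. It has a unique fixed point, which we still call $K$. By Gronwall's lemma, $\|R\|_1$ and $\|K\|_{C^{1/2}}$ are bounded independently of $s$.

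\emph{Step 2: proof of} (b). Let $s_j\to s$. Along a subsequence, the fixed points $K_j$ converge uniformly to some $K'$. The corresponding times $t_\ell$ converge for a.e.\ $\ell$, so the sources converge in $L^1L^2$. By Lemma \ref{fast}(b), $R_j(t)$ converges weakly in $H^1$, for every $t$, to the function $R'(t)$ built from $s$ and $K'$. Since $\LL R_j(t)$ and $\partial_xg_j(t)$ are bounded in $L^2$, the functions $g_j(t,\cdot)$ converge locally uniformly to $g'(t,\cdot)$. Hence $K'$ is the fixed point for $s$.

\emph{Step 3: proof of} (a). The change of time $t'=(1+\delta)t$ turns $P_\delta$ into $P$. It turns $s$ into a motion of speed at most $(1+\delta)^{-1}$, and it leaves $h$ unchanged. By Proposition \ref{irwin}, the function
\[
u^\delta=R+\int h(\ell)Z_\ell\big((1+\delta)(\cdot-t_\ell)\big)\,\de\ell
\]
is a weak solution for $P_\delta$, and its stress intensity factor has modulus at least $(\delta/3)^{1/4}|K|$. By \eqref{Fdelta}, its source differs from $F$ by at most $C\delta^{1/3}\|K\|_{L^2}$. So \eqref{apriori} gives
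\[
\|u^\delta\|_{L^\infty H^1}+\delta^{1/4}\|K\|_{L^2}\le C\big(\|F\|_*+\delta^{1/3}\|K\|_{L^2}\big).
\]
For small $\delta$ we conclude that
\begin{equation}\label{Kbound}
\|u^\delta\|_{L^\infty H^1}\le C\|F\|_*,\qquad\|K\|_{L^2}\le C\delta^{-1/4}\|F\|_*.
\end{equation}
On the other hand,
\[
F_R-F=\big(1-(1+\delta)^{-2}\big)\ddot R+\int h(\ell)(F_\ell-F^\delta_\ell)(\cdot-t_\ell)\,\de\ell.
\]
Now (a) follows from \eqref{Fdelta}, \eqref{volterra}, and \eqref{Kbound}.

\emph{Step 4: proof of} (c). The difference $V_F-\dot R$ is the weak solution with source $\partial_t\mathcal TK$. Its norm in $L^\infty H^1$ is therefore at most $C\delta^{-2/3}\|K\|_{L^2}$. The distributions $Z_\ell$ form a bounded family, so the definition of $u^\delta$ gives
\[
\Big|\iint m\phi\dot R\Big|\le C_\phi\big(\|u^\delta\|_{L^\infty H^1}+\|K\|_{L^2}\big).
\]
We conclude by \eqref{Kbound}.
\end{proof}

\begin{theorem}\label{local}
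For every $s\in\mathcal S_1$ and $F\in L^1L^2$ there is a unique weak solution $u$ for $P$. There is a function $k=k_s\in L^2(0,1)$, linear in $F$, such that \eqref{J} and \eqref{apriori} hold. Moreover, for fixed $F$ and $\eta>0$, there is a continuous map $s\mapsto K^\eta_s$ from $\mathcal S_1$ to $C([0,1])$ such that
\begin{equation}\label{structure}
\|k_s-\omega(\dot s)K^\eta_s\|_{L^2(0,1)}\le\eta\qquad\text{for every }s\in\mathcal S_1.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{dense}(a), the sources $F_R$ form a dense subspace of $L^1L^2$. By Proposition \ref{irwin} and \eqref{apriori}, the map $F_R\mapsto(u_R,\omega(\dot s)K)$ is well defined, linear, and bounded on this subspace. We extend it by continuity. The weak formulation and \eqref{J} pass to the limit.

To get \eqref{structure}, approximate $F$ by a smooth source with compact support and apply Lemma \ref{dense}(a) and (b) with $\delta$ small. All the constants are independent of $s$.

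It remains to prove uniqueness. Let $u$ be any weak solution with zero source, and let $\phi$ and $z$ be as in Lemma \ref{fast}(a). For every $F\in C_c^\infty((0,1)\times\re^2)$,
\[
\iint mF\dot z=-\iint m\dot Fz=-\mathcal B_\delta(V_F,z)=-\iint m\phi V_F.
\]
Hence $\|\dot z\|_{L^\infty L^2}\le C_\phi\delta^{-11/12}$, by Lemma \ref{dense}(c). Since $\mathcal B_0(u,z)=0$,
\[
\iint m\phi u=\mathcal B_\delta(z,u)-\mathcal B_0(u,z)=\big(1-(1+\delta)^{-2}\big)\iint m\dot u\dot z=O(\delta^{1/12}).
\]
Letting $\delta\to0$, we obtain $u=0$.
\end{proof}

We now return to the body $\Omega$ and to an arbitrary final time $T$.

\begin{theorem}\label{main}
Let $s$ be admissible and let the data satisfy \eqref{data}. Then there is a unique weak solution $u$, and it belongs to $C([0,T];\mathcal V_{s(T)})\cap C^1([0,T];L^2(\Omega))$. It has a dynamic energy release rate
\[
G=\frac\pi4\,a(s)\,k^2,\qquad k\in L^2(0,T),
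\]
which vanishes a.e.\ on $\{\dot s=c(s)\}$. Formula \eqref{energy} holds for every $t\in[0,T]$.

In particular, for a positive continuous toughness $\kappa$, the balance \eqref{edb} holds for every $t$ if and only if $|k|=2\sqrt{\kappa(s)/(\pi a(s))}$ a.e.\ on $\{\dot s>0\}$.
\end{theorem}

\begin{proof}
Existence follows from Lemma \ref{galerkin}. Extend $f$ by zero and $s$ by constants outside $[0,T]$. Let $u$ be any weak solution, and continue it beyond $T$.

\emph{Step 1: reduction to the model.} Fix $t_0\in[0,T]$. Introduce the coordinates of Section \ref{model} around $\gamma(s(t_0))$, and shift time so that $t_0$ becomes $1/2$. Let $u^*$ be the solution on the time interval $[0,1]$ with the crack frozen at $\Gamma(t_0)$ and with the Cauchy data of $u$ at time $1/2$.

For $1/2\le t\le1$, the difference $u-u^*$ vanishes outside $B_2$. This is the usual finite propagation argument, with an energy weight that vanishes on $B_1$ and whose support recedes at speed $1.1$. It applies after mollification in time, since the crack does not change on the support of the weight.

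Let $\zeta\in C_c^\infty(B_{10})$ be radial and equal to $1$ on $B_5$. Let $\chi_0(t)$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\ge1/4$. Set
\begin{equation}\label{source}
F=P(\chi_0\zeta u^*)\in L^1L^2,\qquad\hat u=\chi_0\zeta u^*+\one_{t>1/2}(u-u^*).
\end{equation}
For $t>1/2$ we have $\hat u=\zeta u$, and $\partial_y\zeta=0$ on the axis. Hence $\hat u$ is a weak solution of the model with source $F$, for the motion that equals $0$ before time $1/2$ and follows the tip afterwards. Note that $F$ does not depend on the motion after $t_0$.

By Theorem \ref{local}, $u$ is determined by its Cauchy data at $t_0$ on a time interval whose length does not depend on $t_0$. This proves uniqueness.

\emph{Step 2: the energy release rate.} For fields $\Xi=\psi\partial_x$ supported near the tip, the identity in Definition \ref{defG} is the first formula in \eqref{J}. In the undilated coordinates we have $\partial_x=c\gamma'$ and $m=\sqrt{\det A}$ on $\Gamma$. Thus $G=\frac\pi4a(s)k^2$.

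If $\psi$ vanishes near the trajectory of the tip, then $\psi D_\e u$ is a test function, so $\mathcal J_x(\psi)=0$. In the same way, the right-hand side in Definition \ref{defG} is zero for fields supported away from $\Gamma$. It is then zero for all fields that vanish on $\Gamma$: multiply by $\chi(|y|/\e)$ and use dominated convergence. A partition of unity gives the identity for every $\Xi$. By \eqref{structure}, $k=0$ a.e.\ where the tip has the wave speed.

\emph{Step 3: the energy.} For $t>1/2$, the triple $(\hat u,\zeta u^*,F)$ coincides with $(u,u^*,f)$ on $B_5$. Outside $B_2$ we have $u=u^*$ and $\hat u=\zeta u^*$. Both $u^*$ and $\zeta u^*$ satisfy the classical energy identity on a fixed domain. The second formula in \eqref{J} therefore gives
\[
\mathcal E(t)-\mathcal E(t_0)+\int_{t_0}^tG\dot s\,\de\tau=\int_{t_0}^t\langle f,\dot u\rangle\,\de\tau
\]
for a.e.\ $t$ in a right neighborhood of $t_0$ of fixed length. This holds for every $t_0$. Subtracting the identities for two nearby starting times, we obtain \eqref{energy} at all times.

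In particular $\mathcal E$ is continuous, so the weak continuity of $(u,\dot u)$ is strong. The last assertion follows by comparing \eqref{edb} with \eqref{energy}.
\end{proof}

\begin{remark}
The solutions of \cite{CLT} are sums of an $H^2$ function and of $k$ times an explicit singular function. In our coordinates, their traction and jump behave like $\frac k2(1-\dot s^2)^{1/4}\rho^{-1/2}$ and $2k(1-\dot s^2)^{-1/4}\rho^{1/2}$. The closure integral in Proposition \ref{irwin} then shows that this $k$ agrees with ours up to sign.

The weights $a$ agree for $A=I$. For general $A$, the expression in \cite{CLT} contains one more factor $|A^{1/2}n|$. Our value can be checked with $A=c^2I$, for which the static field $k\operatorname{Im}\sqrt{(x_1+ix_2)/c}$ has energy release rate $\frac\pi4ck^2$.
\end{remark}

\section{Griffith's criterion}\label{sec-grif}

\begin{theorem}\label{coupled}
Let $\kappa\colon(0,L)\to(0,\infty)$ be continuous, let $\ell_0\in(0,L)$, and let the data satisfy \eqref{data} with $s(0)=\ell_0$. Then there are $T^*\in(0,T]$ and a Lipschitz function $s\colon[0,T^*)\to(0,L)$ with $s(0)=\ell_0$ such that \eqref{griffith} holds a.e.\ in $(0,T^*)$, where $G$ is the energy release rate of the corresponding weak solution. The balance \eqref{edb} holds for every $t<T^*$. Moreover, either $T^*=T$ or $s(t)\to L$ as $t\to T^*$.
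\end{theorem}

\begin{proof}
It is enough to solve the problem for $1/2<t<1$ in the model, with the fixed source \eqref{source}. Indeed, the state reached at the end of this step is again of finite energy, so the step can be repeated. Its duration is bounded from below while the tip stays in a compact subset of $(0,L)$. Finally, \eqref{edb} follows from \eqref{griffith} and Theorem \ref{main}.

In the model we look for $s$ in the compact convex set $\mathcal S'=\{s\in\mathcal S_1:s(1/2)=0\}$. The last two conditions in \eqref{griffith} become
\begin{equation}\label{crit}
|k_s|\le k_*(s),\qquad\big(|k_s|-k_*(s)\big)\dot s=0\qquad\text{a.e. in }(1/2,1),
\end{equation}
for a positive continuous function $k_*$. For $z\ge0$ define
\[
\Phi(z)=\max\Big\{0,\frac{z^4-1}{z^4+1}\Big\}.
\]
Then
\begin{equation}\label{Phi}
\omega(\Phi(z))=\frac1{\max\{1,z\}},\qquad|\Phi(z)-\Phi(z')|\le C\,\frac{|z-z'|}{\max\{1,z\}}.
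\end{equation}

Let $z^j_s=|K^{1/j}_s|/k_*(s)$, with $K^\eta_s$ as in Theorem \ref{local}. By Schauder's theorem there is $s_j\in\mathcal S'$ with $\dot s_j=\Phi(z^j_{s_j})$ on $(1/2,1)$. By \eqref{Phi}, the function $\tilde k_j=\omega(\dot s_j)K^{1/j}_{s_j}$ satisfies \eqref{crit} with $s_j$ in place of $s$ and $\tilde k_j$ in place of $k_s$. Passing to a subsequence, we may assume that $s_j\to s$ uniformly.

We claim that the velocities converge strongly. All norms below are taken on $(1/2,1)$. By \eqref{structure},
\[
\big\|\omega(\dot s_j)\big(K^{1/j}_{s_j}-K^{1/i}_{s_j}\big)\big\|_{L^2}\le\frac1i+\frac1j.
\]
Together with \eqref{Phi}, this gives
\[
\|\dot s_j-\Phi(z^i_{s_j})\|_{L^2}\le C\Big(\frac1i+\frac1j\Big).
\]
For fixed $i$, the functions $z^i_{s_j}$ converge uniformly as $j\to\infty$. Hence $(\dot s_j)$ is a Cauchy sequence in $L^2$, and the claim follows.

Consequently $\omega(\dot s_j)K^{1/i}_{s_j}\to\omega(\dot s)K^{1/i}_s$ in $L^2$ for each $i$. Using \eqref{structure} again, we get $k_{s_j}\to k_s$, and so $\tilde k_j\to k_s$, in $L^2$. Thus \eqref{crit} passes to the limit.

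Finally, on $\{\dot s=1\}$ we have $k_s=0$ a.e.\ by \eqref{structure}, and $|k_s|=k_*(s)>0$ a.e.\ by \eqref{crit}. This set is therefore negligible.
\end{proof}

The conclusion cannot be strengthened to uniqueness, even for a straight crack that starts from equilibrium under a constant load.

\begin{proposition}\label{nonunique}
Let $\Omega=B_{20}$, $A=I$, and $\kappa=\pi/4$. Let $\Gamma$ be the horizontal diameter, oriented to the right, with initial tip at the origin. Take a radial $\zeta_0\in C_c^\infty(B_5)$ equal to $1$ on $B_2$, and set, in polar coordinates,
\[
u^0=\zeta_0\,(r^{1/2}+r^{7/6})\sin(\vartheta/2),\qquad u^1=0,\qquad f=-\Delta u^0\in L^2(\Omega).
\]
Then infinitely many motions satisfy \eqref{griffith} on a time interval of length $1/2$.
\end{proposition}

\begin{proof}
We are in the model with $m=b=1$ and initial time $1/2$, and $s$ denotes the abscissa of the tip. Here $Z_\ell=\alpha^\flat_\ell\one_{t>r}$, $F_\ell=0$, and $u^*=u^0$. For every $s\in\mathcal S'$, the function $R=\chi_0u^0$ belongs to $\mathcal R_s$, and $F_R$ is the source \eqref{source}.

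For $t\ge1/2$ and $0<x<1$ we have $\sigma_R=\frac12(x^{-1/2}+x^{1/6})$. Hence $g(t,x)=1+\beta x^{2/3}$ for a constant $\beta>0$. By Proposition \ref{irwin} and uniqueness of the weak solution,
\[
k_s=\omega(\dot s)\,(1+\beta s^{2/3}).
\]
Since $k_*=1$, formula \eqref{Phi} shows that every solution of $\dot s=\Phi(1+\beta s^{2/3})$ satisfies \eqref{griffith}. Near $s=0$ the right-hand side is comparable to $s^{2/3}$. So for every $t_1\ge1/2$ there is a solution that vanishes up to time $t_1$ and is positive afterwards.
\end{proof}

\begin{remark}
The load in this example is only square integrable. We do not know whether the motion in Theorem \ref{coupled} is unique for smooth data on a curved path.
\end{remark}

\end{document}
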